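\documentclass{amsart}

\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\mathbf p}
\newcommand{\q}{\mathbf q}
\newcommand{\rr}{\mathbf r}
\newcommand{\vv}{\mathbf v}
\newcommand{\CAT}{\operatorname{CAT}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}

\numberwithin{equation}{section}

\begin{document}

\title{On expansive motions with prescribed endpoints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 52C25; Secondary 53A04, 53C23}


\begin{abstract}
We determine when a subset of the plane can be moved to a prescribed position by a continuous motion during which no distance decreases. For a finite set or a continuum, this is possible exactly when the final map extends to an orientation-preserving homeomorphism of the plane under which no taut string between points of the set becomes shorter. For two rectifiable simple closed curves, the condition is that neither the distances measured through the inside nor those measured through the outside decrease. Combined with Reshetnyak's majorization theorem, this yields the convexification theorems of Connelly, Demaine, and Rote and of Pardon, together with a description of all convex curves that can be reached. It also follows that every orientation-preserving homeomorphism of the plane that decreases no distance is the end of an expansive isotopy.
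\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Put an elastic loop on a table, draw a second loop beside it, and assign to each point of the first a destination on the second. We would like to slide every point to its destination so that no two points ever move closer together. A motion with this property is called \emph{expansive}. When does one exist? The same question can be asked about a linkage, a finite set, or any other subset of the plane.

The known existence theorems do not allow the destination to be chosen. Connelly, Demaine, and Rote \cite{cdr} proved that a simple polygon has a length-preserving expansive motion to \emph{some} convex polygon, and Streinu \cite{streinu} gave a second proof. Pardon \cite{pardon} extended this to all rectifiable simple closed curves. When the destination is prescribed, the obvious necessary condition is that every final distance be at least the corresponding initial one. That condition does give a motion in $\R^4$ \cite{alexander}, which is the basis of Bezdek and Connelly's proof of the planar Kneser--Poulsen conjecture \cite{bc}. It need not give a motion in the plane, or even in $\R^3$ \cite{bc,belk,ctz}. Rote, Santos, and Streinu \cite{rss} described the cone of \emph{infinitesimal} expansive motions of a planar point set. To our knowledge, no criterion has been given for the existence of an actual motion between two given positions.

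This paper gives such a criterion (Theorem \ref{main}). Think of the points as pins, tie a string from one pin to another along any route among the rest, and pull it taut. During an expansive motion the length of every such string is nondecreasing. We show that this is the only obstruction, and that it is enough to compare the two ends of the motion. For $n$ points and a given isotopy class, at most $\binom n2$ inequalities have to be checked. For two rectifiable simple closed curves, one compares distances through the inside and distances through the outside (Theorem \ref{curves}).

If the second curve is convex and arc length is to be preserved, the outside condition holds automatically. The inside condition is then exactly the conclusion of Reshetnyak's majorization theorem \cite{resh}. So the convex curves into which a given curve can be unfolded are precisely the Reshetnyak majorants of its inside (Corollary \ref{convex}). This contains the main theorem of \cite{pardon}. The convexification theorem of \cite{cdr} is not used in the proof.

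The proof runs the motion backwards. We contract the final configuration while holding fixed, to first order, the segments that have no length to spare. The main new step is to show that these segments neither cross nor surround a vertex (Proposition \ref{pointed}), provided that the initial configuration is measured in a metric of slightly negative curvature. The Farkas Lemma and the Maxwell--Cremona Theorem then produce an infinitesimal contraction, as in \cite{cdr}. The importance of pointed graphs in this step was recognized in \cite{streinu,rss}, and our passage from finite sets to general ones is modeled on that of \cite{pardon}. The idea of following the largest ratio of lengths, and of using negative curvature to keep the maximally stretched geodesics from crossing, comes from Thurston's work on hyperbolic surfaces \cite{thurston}; see also \cite{gk}. Wolenski \cite{wolenski} studies a flat analogue of Thurston's theory and obtains $1$-Lipschitz maps between polygons from inequalities between intrinsic distances. Those papers concern Lipschitz maps between surfaces, and not motions within the plane.

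\subsection{Notation}

All homeomorphisms of the plane are understood to preserve orientation. To avoid trivialities, all sets have at least two points.
\begin{description}
\item[Motion] a jointly continuous family of maps $f_t:X\to\R^2$, $t\in[0,1]$, where $X\subseteq\R^2$ and $f_0$ is the inclusion. It is \emph{expansive} if $|f_t(x)-f_t(y)|$ is nondecreasing in $t$ for all $x,y\in X$.
\item[Configuration] a tuple $\p=(p_1,\ldots,p_n)$ of distinct points of the plane. We also write $\p$ for the underlying set.
\item[String] a path with both ends in $\p$ that otherwise avoids $\p$.
\item[Taut length] the infimum $\ell_\p(\alpha)$ of the lengths of all strings that are homotopic to the string $\alpha$ through strings.
\item[Chord] a segment $e=[p_i,p_j]$ containing no other point of $\p$. Its length is $|e|$.
\end{description}
A homeomorphism $h$ \emph{lengthens the strings of} $\p$ if $\ell_\p(\alpha)\leq\ell_{h\p}(h\alpha)$ for every string $\alpha$.

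\section{The Criterion and its Consequences}\label{criterion}

\subsection{Preliminaries}

Let $Y(\p)$ be the metric completion of the universal cover of $\R^2-\p$. The completion adds points lying over $\p$, which we call \emph{cone points}. We use the following standard facts.
\begin{itemize}
\item[(a)] The directions at a cone point are parameterized by an angular coordinate ranging over all of $\R$. The angle between two directions is the smaller of $\pi$ and the difference of their coordinates. The deck transformations fixing the cone point form an infinite cyclic group, whose generators shift the coordinate by $\pm2\pi$.
\item[(b)] The space $Y(\p)$ is $\CAT(0)$, and a geodesic between cone points is a concatenation of lifts of chords. If the plane instead carries a complete metric of constant curvature $-\kappa^2$, the same construction gives a $\CAT(-\kappa^2)$ space. Indeed, in a triangulation with $\p$ among the vertices, every vertex link is a circle of length $2\pi$ or a line; see \cite[Chapter II.5]{bh}.
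\item[(c)] The distance between the ends of a path in $Y(\p)$ is at most the length of its projection. A string lifts to a path between cone points, and the distance between these is its taut length. Two strings are homotopic exactly when they have lifts with the same ends.
\item[(d)] A homeomorphism $h$ lifts to a homeomorphism $Y(\p)\to Y(h\p)$ that conjugates one deck group to the other.
\end{itemize}
By (b) and (c), $h$ lengthens the strings of $\p$ if and only if
\begin{equation}\label{chordtest}
\ell_\p(h^{-1}e)\leq|e|\quad\text{for every chord $e$ of $h\p$.}
\end{equation}

Given a configuration $\q$, fix smooth bump functions $\chi_i$ with disjoint supports and $\chi_i(q_i)=1$. For $\q'$ near $\q$, put $g_{\q'}(x)=x+\sum_i\chi_i(x)(q_i'-q_i)$. This diffeomorphism takes $\q$ to $\q'$, and it tends to the identity in $C^1$ as $\q'\to\q$.

\begin{lemma}\label{near}
For each configuration $\q$ there is $\epsilon>0$ with the following property. If $i\neq j$ and a string from $q_i$ to $q_j$ has length less than $|q_i-q_j|+\epsilon$, then the geodesic joining the ends of its lift projects isometrically onto $[q_i,q_j]$. In particular, if $\q'$ is close enough to $\q$, this holds for the string $g_{\q'}^{-1}e'$ whenever $e'=[q_i',q_j']$ is a chord of $\q'$.
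\end{lemma}

\begin{proof}
The geodesic projects to a concatenation of chords that is no longer than the string. Only finitely many concatenations of chords have length below a given bound. The only one from $q_i$ to $q_j$ of length $|q_i-q_j|$ is the segment.
\end{proof}

Call a path of configurations \emph{normalized} if its first point stays at the origin and its second stays on the positive horizontal axis. Every path can be normalized by a continuous family of orientation-preserving isometries.

\begin{lemma}\label{compact}
For $m=1,2,\ldots$, let $\rr^m(t)$, $t\in[0,1]$, be a normalized path of configurations of $n_m$ points, with $n_m$ nondecreasing in $m$. Suppose that each $d^m_{ij}(t)=|r^m_i(t)-r^m_j(t)|$ is monotone in $t$ and is at most a constant $D_{ij}$, and that $d^m_{12}(t)$ is bounded below by a positive constant. Then, after reparameterizing the paths and passing to a subsequence, $r^m_i(t)$ converges uniformly in $t$ for every $i$.
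\end{lemma}

\begin{proof}
Choose $c_{ij}>0$ with $\sum c_{ij}D_{ij}\leq1$, and use a constant multiple of
\begin{equation}
t+\sum_{i<j\leq n_m}c_{ij}\,|d^m_{ij}(t)-d^m_{ij}(0)|
\end{equation}
as the new time. Each $d^m_{ij}$ is then Lipschitz, uniformly in $m$. The first coordinate of $r^m_i$ and the absolute value of its second coordinate are uniformly continuous functions of $(d^m_{12},d^m_{1i},d^m_{2i})$, so they are equicontinuous in $t$. The second coordinate can change sign only by passing through zero, so it is equicontinuous as well. Now apply the Arzel\`a--Ascoli Theorem and a diagonal argument.
\end{proof}

\subsection{Main Result}

\begin{theorem}\label{main}
Let $X\subseteq\R^2$.
\begin{itemize}
\item[(1)] If a homeomorphism $h$ of the plane lengthens the strings of every finite subset of $X$, then there is an expansive motion of $X$ with $f_1=h|_X$.
\item[(2)] If $X$ is finite or is a continuum, then the final map of every expansive motion of $X$ extends to such a homeomorphism.
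\end{itemize}
\end{theorem}

The substance of the theorem is the finite case of (1), which is proved in sections \ref{program}--\ref{maxwells}.

\begin{proposition}\label{finite}
If $h$ lengthens the strings of $\p$, then there is an expansive motion from $\p$ to $h\p$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
For (1), we may assume that $X$ is infinite. Let $x_1,x_2,\ldots$ be distinct points that are dense in $X$. Apply Proposition \ref{finite} to $(x_1,\ldots,x_m)$ for each $m\geq2$, and normalize the resulting motions. Lemma \ref{compact} gives a limit $f_t$, defined on all the $x_i$, along which no distance decreases. At $t=0$ and $t=1$ it agrees with the inclusion and with $h$, up to orientation-preserving isometries. We remove these isometries by adding a rigid motion at each end. Since
\begin{equation}
|f_t(x_i)-f_t(x_j)|\leq|h(x_i)-h(x_j)|
\end{equation}
and $h$ is continuous, $f_t$ extends to a jointly continuous expansive motion of $X$.

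For (2), an expansive motion consists of embeddings, so it extends to an isotopy $h_t$ of the plane with $h_0$ the identity. This is elementary for a finite set, and for a continuum it is the theorem of Oversteegen and Tymchatyn \cite{ot}. Let $\alpha$ be a string of a configuration $\p\subseteq X$. Put $\q(t)=h_t\p$ and $L(t)=\ell_{\q(t)}(h_t\alpha)$.

Fix $t$, and form the diffeomorphisms $g_{\q'}$ relative to $\q(t)$. For $t'$ near $t$, the maps $h_{t'}h_t^{-1}$ and $g=g_{\q(t')}$ are isotopic relative to $\q(t)$. Since $g$ is close to the identity in $C^1$, the function $L$ is continuous. If $t'$ is slightly larger than $t$, then by Lemma \ref{near} each chord $e'=[q_i(t'),q_j(t')]$ satisfies
\begin{equation}
\ell_{\q(t)}(g^{-1}e')=|q_i(t)-q_j(t)|\leq|e'|.
\end{equation}
By (\ref{chordtest}), $L(t)\leq L(t')$. A continuous function with this property at every $t$ is nondecreasing, so $h=h_1$ lengthens the strings of $\p$.
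\end{proof}

\begin{corollary}\label{plane}
Let $h$ be an orientation-preserving homeomorphism of the plane with $|h(x)-h(y)|\geq|x-y|$ for all $x$ and $y$. Then $h$ is joined to the identity by an expansive isotopy.
\end{corollary}

\begin{proof}
The map $h^{-1}$ does not increase the length of any path, so (\ref{chordtest}) holds for every configuration. Apply Theorem \ref{main} with $X=\R^2$. Each $f_t$ is continuous, injective, and proper, and hence is a homeomorphism.
\end{proof}

\subsection{Simple Closed Curves}

Let $\gamma:\R/2\pi\to\R^2$ be a rectifiable simple closed curve. Write $\Omega^+_\gamma$ and $\Omega^-_\gamma$ for the closures of its inside and its outside. For real numbers $s$ and $t$, let $d^\pm_\gamma(s,t)$ be the infimum of the lengths of paths in $\Omega^\pm_\gamma$ that are homotopic there, with ends fixed, to the path along $\gamma$ from parameter $s$ to parameter $t$. Thus $d^+_\gamma$ is the usual geodesic distance through the inside, while $d^-_\gamma$ also records how often the path goes around the curve.

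\begin{theorem}\label{curves}
Let $\gamma_0$ and $\gamma_1$ be counterclockwise rectifiable simple closed curves. There is an expansive motion taking $\gamma_0(s)$ to $\gamma_1(s)$ for all $s$ if and only if
\begin{equation}\label{inout}
d^+_{\gamma_0}\leq d^+_{\gamma_1}\quad\text{and}\quad d^-_{\gamma_0}\leq d^-_{\gamma_1}.
\end{equation}
If both curves have unit speed, then every such motion preserves arc length.
\end{theorem}

\begin{proof}
The length of each subarc is nondecreasing during an expansive motion, which gives the last assertion. By the Schoenflies Theorem there are homeomorphisms $h$ of the plane with $h\circ\gamma_0=\gamma_1$. In view of Theorem \ref{main}, it suffices to show that such an $h$ lengthens the strings of every configuration on $\gamma_0$ if and only if (\ref{inout}) holds.

Suppose that $\p$ lies on a curve $\gamma$. The universal cover of $\Omega^\pm_\gamma$ lifts to closed embeddings in $Y(\p)$, whose images we call \emph{tiles}. The tiles cover $Y(\p)$. They are glued in the pattern of a tree along lifts of the closed arcs into which $\p$ cuts $\gamma$. In particular, each component of the complement of a tile is attached to it along a single lifted arc. All of this is clear for a round circle, and it follows in general from the Schoenflies Theorem and (d). By (c), the two boundary points of a tile with parameters $s$ and $t$ are at distance at most $d^\pm_\gamma(s,t)$.

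Assume (\ref{inout}). Let $\p$ lie on $\gamma_0$, and let $e=[q_i,q_j]$ be a chord of $\q=h\p$. Call a line \emph{good} if it misses $\q$ and meets $\gamma_1$ in a finite set. By Crofton's formula, almost every line is good. Choose good lines meeting short arcs of $\gamma_1$ that start at $q_i$ and at $q_j$. If these two lines differ, choose a third good line crossing them close to those meeting points. Following the two short arcs and these lines, we obtain a string $\sigma$ from $q_i$ to $q_j$ whose length exceeds $|e|$ by as little as we please. By Lemma \ref{near}, it is homotopic to $e$.

The string $\sigma$ consists of finitely many pieces, each lying in $\Omega^+_{\gamma_1}$ or in $\Omega^-_{\gamma_1}$ and having its ends on $\gamma_1$. Each piece has length at least $d^\pm_{\gamma_1}(s,t)$ for the appropriate $s$, $t$, and sign. The corresponding piece of a lift of $h^{-1}\sigma$ lies in a tile, so its ends are at distance at most $d^\pm_{\gamma_0}(s,t)\leq d^\pm_{\gamma_1}(s,t)$. Adding over the pieces, we find that $\ell_\p(h^{-1}e)$ is at most the length of $\sigma$. This proves (\ref{chordtest}).

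Conversely, assume that $h$ lengthens strings, and fix $s$, $t$, and a sign. Choose $\p$ containing $\gamma_0(s)$ and $\gamma_0(t)$ and cutting $\gamma_0$ into arcs of length less than $\epsilon$. In a tile of the chosen sign, let $a$ and $b$ be the cone points with parameters $s$ and $t$. Let $\sigma$ be the geodesic of $Y(\p)$ joining them, parameterized with constant speed. By assumption, its length is at most $d^\pm_{\gamma_1}(s,t)$.

Each excursion of $\sigma$ out of the tile has both ends on one lifted arc. Being a geodesic, it therefore has length less than $\epsilon$. Replacing each excursion by the subarc with the same ends gives a path $\sigma'$ in the tile that stays within $2\epsilon$ of $\sigma$. As $\epsilon\to0$, a subsequence of the projections of the paths $\sigma$ converges uniformly to a path of length at most $d^\pm_{\gamma_1}(s,t)$. The projections of the paths $\sigma'$ have the same limit. So the limit lies in $\Omega^\pm_{\gamma_0}$ and belongs to the homotopy class defining $d^\pm_{\gamma_0}(s,t)$. This proves (\ref{inout}).
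\end{proof}

\begin{corollary}\label{convex}
Let $\gamma_0$ and $\gamma_1$ be counterclockwise unit speed simple closed curves, with $\gamma_1$ convex. There is a length-preserving expansive motion from $\gamma_0$ to $\gamma_1$ if and only if
\begin{equation}\label{majorant}
d^+_{\gamma_0}(s,t)\leq|\gamma_1(s)-\gamma_1(t)|\quad\text{for all $s$ and $t$.}
\end{equation}
For every $\gamma_0$ there is at least one such $\gamma_1$.
\end{corollary}

\begin{proof}
Since $\gamma_1$ is convex, (\ref{majorant}) is the first half of (\ref{inout}). The nearest point projection retracts $\Omega^-_{\gamma_1}$ onto $\gamma_1$ without increasing lengths. Hence $d^-_{\gamma_1}(s,t)=|s-t|\geq d^-_{\gamma_0}(s,t)$, and the second half of (\ref{inout}) always holds.

Since $\gamma_0$ is rectifiable, the length metric of $\Omega^+_{\gamma_0}$ is finite, and it is $\CAT(0)$ by \cite[Theorem 2.1]{bishop}. Reshetnyak's theorem \cite{resh} states that for any closed rectifiable curve in a $\CAT(0)$ space, there is a $1$-Lipschitz map from a compact convex plane region to the space that takes the boundary of the region onto the curve and preserves its arc length. Apply this to $\gamma_0$. The region is not a segment, because $\gamma_0$ is injective. Its boundary, reflected if necessary, is a curve $\gamma_1$ satisfying (\ref{majorant}).
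\end{proof}

\subsection{Examples}

Take a symmetric dart, that is, a quadrilateral with one reflex vertex lying on an axis of symmetry. Reflect that vertex across the line through its two neighbors. The result is a convex kite with the same edge lengths, and no Euclidean distance has decreased. However, the inside distance between the two neighbors has decreased, so no expansive motion leads from the dart to the kite. More generally, (\ref{majorant}) shows that each reflex vertex of a polygon is straight in every convex curve into which the polygon can be unfolded.

Next let $X$ be a rectifiable arc, and let $h$ be a homeomorphism of the plane taking it onto a segment and preserving its arc length. For a finite subset of the segment, the chords are just the intervals between consecutive points, and their preimages are subarcs of the same length. Thus (\ref{chordtest}) is immediate, and every rectifiable arc can be straightened expansively.

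Finally, let $X$ be a connected plane linkage with vertex set $\p$, and let $f$ be an embedding of $X$ that is isometric on each bar. A motion ending at $f$ can exist only if $f$ extends to a homeomorphism $h$. In that case $h$ is unique up to isotopy relative to $X$, by the Alexander trick in each face. An expansive motion ending at $f$ then exists if and only if the finitely many inequalities (\ref{chordtest}) hold. Necessity is Theorem \ref{main}. For sufficiency, Proposition \ref{finite} moves the vertices with the bar lengths fixed. The points on the bars move expansively too, because for $x=(1-\mu)a+\mu b$ we have
\begin{equation}
|x-y|^2=(1-\mu)|a-y|^2+\mu|b-y|^2-\mu(1-\mu)|a-b|^2.
\end{equation}

\section{A Relative Version of the CDR Program}\label{program}

\subsection{Notation}

Fix a configuration $\p$. A \emph{marked configuration} is a configuration $\rr$ together with an isotopy class, relative to $\p$, of homeomorphisms $h$ with $h\p=\rr$. The marked configurations form a covering space of the space of configurations, with local sections given by the diffeomorphisms $g_{\rr'}\circ h$. In particular, a marking is carried along any path of configurations.

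For $\kappa>0$, give the plane containing $\p$ the metric
\begin{equation}
d\rho^2+\kappa^{-2}\sinh^2(\kappa\rho)\,d\theta^2
\end{equation}
in polar coordinates. This metric is complete and has curvature $-\kappa^2$. It is at least as large as the Euclidean metric, and converges to it locally uniformly as $\kappa\to0$. Let $Y_\kappa(\p)$ and $\ell^\kappa_\p$ be the completed cover and the taut length for this metric. The plane containing $\rr$ always keeps its Euclidean metric. Define
\begin{equation}
\lambda_\kappa(\rr)=\max\left\{\frac{\ell^\kappa_\p(h^{-1}e)}{|e|}:\text{$e$ is a chord of $\rr$}\right\},
\end{equation}
and call a chord \emph{tight} if it attains the maximum.

Let $\phi$ be the map from the cone points of $Y(\rr)$ to those of $Y_\kappa(\p)$ given by a lift of $h^{-1}$. By (b) and (c), $\lambda_\kappa(\rr)$ is the Lipschitz constant of $\phi$. Since $g_{\rr'}$ is nearly isometric, $\lambda_\kappa$ is a continuous function of the marked configuration. It is unchanged when an isometry is applied to $\rr$ and $h$. Adding over the chords that make up a segment, we obtain
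\begin{equation}\label{lower}
|p_i-p_j|\leq\lambda_\kappa(\rr)\,|r_i-r_j|\quad\text{for all $i$ and $j$.}
\end{equation}

\subsection{Outline of the Program}

Call a set $T$ of chords \emph{pointed} if every point of the plane is the center of an open half-disc that meets no chord of $T$. In other words, the chords do not cross, and those at each vertex lie in a closed half-plane. The following two statements are proved in sections \ref{tights} and \ref{maxwells}.

\begin{proposition}\label{pointed}
For every $\kappa>0$ and every marked configuration, the set of tight chords is pointed.
\end{proposition}

\begin{proposition}[Compare \cite{cdr,streinu,rss}]\label{velocity}
Suppose that three points of $\rr$ span a triangle containing all the others in its interior. Let $T$ be a pointed set of chords that omits a side of the triangle. Then there are velocities $v_i\in\R^2$ with
\begin{equation}\label{contract}
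(r_i-r_j)\cdot(v_i-v_j)\leq0\quad\text{for all $i$ and $j$,}
\end{equation}
such that equality holds on every chord of $T$ and the inequality is strict on the omitted side.
\end{proposition}

To use these, we surround the points with a large triangle and contract as far as we can, allowing $\lambda_\kappa$ to grow only very slowly. The two propositions show that we can get stuck only when all three sides of the triangle are tight. At that stage the configuration is nearly a copy of $\p$. The small allowance in $\lambda_\kappa$ absorbs all second order errors, so we never need to integrate a vector field.

\subsection{Proof of Proposition \ref{finite}}

\begin{proof}
Let $\q=h\p$. After an isotopy relative to $\p$, we may assume that $h$ is a diffeomorphism equal to the identity outside a disc $D$ about the origin, with $\p$ and $\q$ in the interior of $D$.

\emph{Step 1: adding a triangle.} Let $\epsilon>0$ be small and $R$ large. Append to both $\p$ and $\q$ the vertices of an equilateral triangle with center $0$ and circumradius $R$, and keep the names $\p$ and $\q$. Call the new points \emph{outer}, the old ones \emph{inner}, and the segments between outer points \emph{sides}. If $R$ is large enough, then
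\begin{equation}\label{framed}
\ell_\p(h^{-1}e)<(1+\epsilon)|e|\quad\text{for every chord $e$ of $\q$.}
\end{equation}
For a chord between inner points this follows from the hypothesis, since retracting onto $D$ moves any homotopy of strings away from the outer points without increasing lengths. For a side we have $h^{-1}e=e$. For any other chord, $h^{-1}e$ has length at most $|e|+C$ with $C$ independent of $R$, while $|e|\to\infty$ as $R\to\infty$.

Call a configuration $\rr$ \emph{confined} if
\begin{equation}
(1+2\epsilon)^{-1}|p_i-p_j|\leq|r_i-r_j|\leq|q_i-q_j|\quad\text{for all $i$ and $j$.}
\end{equation}
If $\epsilon$ is small and $R$ is large, then the outer points of a confined configuration span a nearly equilateral triangle, and each inner point is at distance nearly $R$ from all three of them. So the inner points lie in the interior of the triangle. Fix such $\epsilon$ and $R$. Put $S(\rr)=\sum_{i<j}|r_i-r_j|$, and fix $\delta>0$ with
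\begin{equation}
(1+\epsilon)\exp(\delta S(\q))<1+2\epsilon.
\end{equation}
By (\ref{framed}), $\lambda_\kappa(\q)<1+\epsilon$ for all small $\kappa$. Fix such a $\kappa$ for now.

\emph{Step 2: an extremal contraction.} Call a path of marked configurations starting at $\q$ \emph{admissible} if all distances are nonincreasing along it and its endpoint $\rr$ satisfies
\begin{equation}\label{admissible}
\log\lambda_\kappa(\rr)+\delta S(\rr)\leq\log\lambda_\kappa(\q)+\delta S(\q).
\end{equation}
The constant path is admissible. At the end of any admissible path we have $\lambda_\kappa(\rr)<1+2\epsilon$. By (\ref{lower}) and monotonicity, every configuration on the path is therefore confined.

Take a sequence of admissible paths for which the final value of $S$ tends to its infimum. By Lemma \ref{compact}, we may assume that, once normalized, they converge uniformly. The limit consists of confined configurations, so its points remain distinct, and the markings converge too. Since $\lambda_\kappa$ is continuous, the infimum is attained. Let $\rr$ be the endpoint of a minimizing path.

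\emph{Step 3: all three sides of $\rr$ are tight.} Suppose not. Propositions \ref{pointed} and \ref{velocity} give velocities $\vv$ satisfying (\ref{contract}), with equality on the tight chords and strict inequality on one side. For $\eta>0$, consider
\begin{equation}
\rr(s)=\rr+s(\vv-\eta\rr).
\end{equation}
Every distance has a strictly negative derivative at $s=0$, so all distances decrease for small $s\geq0$. Moreover $S(\rr(s))\leq S(\rr)-cs+O(s^2)$, where $c>0$ does not depend on $\eta$.

To estimate $\lambda_\kappa(\rr(s))$, let $h$ now denote the marking of $\rr$. Let $L_{ij}$ be the sum of $\ell^\kappa_\p(h^{-1}e)$ over the chords $e$ that make up the segment $[r_i,r_j]$. By Lemma \ref{near} and the triangle inequality in $Y_\kappa(\p)$, for small $s$ we have
\begin{equation}
\lambda_\kappa(\rr(s))\leq\max_{i<j}\frac{L_{ij}}{|r_i(s)-r_j(s)|}.
\end{equation}
If one of the chords in $[r_i,r_j]$ is not tight, the corresponding quotient stays below $\lambda_\kappa(\rr)$ for small $s$. If all are tight, then $L_{ij}=\lambda_\kappa(\rr)|r_i-r_j|$ and $(r_i-r_j)\cdot(v_i-v_j)=0$. The denominator is then $(1-\eta s)|r_i-r_j|+O(s^2)$. Hence
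\begin{equation}
\log\lambda_\kappa(\rr(s))+\delta S(\rr(s))\leq\log\lambda_\kappa(\rr)+\delta S(\rr)+(\eta-\delta c)s+O(s^2).
\end{equation}
With $\eta<\delta c$, we can extend the minimizing path to an admissible path with a smaller final value of $S$. This is a contradiction.

\emph{Step 4: passing to the limit.} Along an admissible path each side remains a chord. By Lemma \ref{near}, the homotopy class of its preimage under the marking never changes, and so is the class of the corresponding side of $\p$. Tightness now gives, for outer indices $k\neq l$,
\begin{equation}\label{sides}
\lambda_\kappa(\rr)\,|r_k-r_l|=\ell^\kappa_\p([p_k,p_l])\longrightarrow|p_k-p_l|\quad\text{as $\kappa\to0$.}
\end{equation}
Also $1\leq\lambda_\kappa(\rr)<1+2\epsilon$, where the lower bound comes from (\ref{lower}) applied to a side.

Normalize $\lambda_\kappa(\rr)\rr$, and let $\rr^*$ be a subsequential limit as $\kappa\to0$. The outer triangle never degenerates along our paths, so it keeps its orientation. By (\ref{sides}), after an orientation-preserving isometry we have $r^*_k=p_k$ for the outer indices $k$. An inner point of $\rr^*$ is a convex combination $r_i^*=\sum\mu_kp_k$ of the outer points, so
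\begin{equation}
\sum\mu_k|p_i-p_k|^2=|p_i-r_i^*|^2+\sum\mu_k|r_i^*-p_k|^2.
\end{equation}
On the other hand, (\ref{lower}) gives $|r_i^*-p_k|\geq|p_i-p_k|$ for each $k$. Therefore $r_i^*=p_i$.

Now discard the outer points and reverse the paths. Taking first $\epsilon$ and then $\kappa$ small, we obtain expansive motions that end at $\q$ and start arbitrarily close to $\p$, up to orientation-preserving isometries. Lemma \ref{compact} gives a limiting motion. Adding a rigid motion at each end, we obtain an expansive motion from $\p$ to $\q$.
\end{proof}

\section{The Structure of the Tight Chords}\label{tights}

In this section we prove Proposition \ref{pointed}. Write $Y=Y(\rr)$, and let $Z$ be $Y_\kappa(\p)$ with its metric divided by $\lambda_\kappa(\rr)$. Then $Z$ has a strictly negative upper curvature bound, and $\phi$ is a $1$-Lipschitz map from the cone points of $Y$ to those of $Z$. If $[a,b]\subset Y$ is a lift of a tight chord, then $d(\phi a,\phi b)=d(a,b)$. Let $\phi_{ab}$ be the isometry from $[a,b]$ onto the geodesic $[\phi a,\phi b]$.

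Call a pair $(y,z)\in Y\times Z$ \emph{compatible} if $d(z,\phi k)\leq d(y,k)$ for every cone point $k$ of $Y$. For example, $(k,\phi k)$ is compatible whenever $k$ is a cone point.

\begin{lemma}\label{extend}
Let $[a,b]$ be a lift of a tight chord, and let $(y,z)$ be compatible. Then $d(z,\phi_{ab}x)\leq d(y,x)$ for all $x\in[a,b]$.
\end{lemma}

\begin{proof}
By compatibility, the inequality holds at $x=a$ and $x=b$. Say that a point $x$ of the open segment $(a,b)$ \emph{sees} $y$ if the geodesic $[x,y]$ has no cone point in its interior. Suppose the inequality fails for $(y,z)$ at a point $x$ that does not see $y$, and let $k$ be the first cone point on $[x,y]$. Then $x$ sees $k$, and
\begin{equation}\label{pass}
d(\phi k,\phi_{ab}x)\geq d(z,\phi_{ab}x)-d(z,\phi k)>d(y,x)-d(y,k)=d(k,x).
\end{equation}
So the inequality also fails for $(k,\phi k)$ at $x$.

Define the \emph{height} of a point of $Y$ to be the distance from its projection to the line containing the chord. Cone points have only finitely many heights. If the lemma is false, we may therefore choose a compatible pair $(y,z)$ for which it fails at a point $x$ seeing $y$, and such that it does not fail for any cone point of smaller height at a point seeing that cone point.

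The set of points of $(a,b)$ that see $y$ is open. Let $I$ be its component containing $x$. On $I$, and by continuity on $\overline I$, the distance to $y$ equals the Euclidean distance between the projections. So if $u$ denotes arc length along $[a,b]$, the function $d(y,\cdot)^2-u^2$ is affine on $\overline I$. Since $Z$ is $\CAT(0)$, the function $d(z,\phi_{ab}(\cdot))^2-u^2$ is convex. Their difference is convex on $\overline I$ and positive at $x$, so it is positive at an endpoint $x_0$ of $I$.

Thus the inequality fails at $x_0$. Hence $x_0\neq a,b$, and $x_0$ does not see $y$. It follows that $y$ has positive height, since a point of height zero that is seen from $x$ lies on $[a,b]$ and is seen from all of $(a,b)$. The length of $[x_0,y]$ equals the distance between the projections of its ends, so it projects to a straight segment. The first cone point $k$ on it therefore has smaller height than $y$. By (\ref{pass}), the inequality fails for $(k,\phi k)$ at $x_0$. This contradicts the choice of $y$.
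\end{proof}

\begin{proof}[Proof of Proposition \ref{pointed}]
Applied to cone points, Lemma \ref{extend} shows that $(x,\phi_{ab}x)$ is compatible for every point $x$ of a lifted tight chord $[a,b]$. Applying the lemma again to these pairs, we see that the maps $\phi_{ab}$ fit together into a $1$-Lipschitz extension of $\phi$ to the union of all lifted tight chords.

Suppose that two segments, each contained in a lifted tight chord, leave a point $x$ at an angle $\theta\in(0,\pi)$. We claim that their images leave $\phi x$ at an Alexandrov angle \emph{strictly} less than $\theta$. For small $s$, the points at distance $s$ from $x$ on the two segments are $2s\sin(\theta/2)$ apart, and their images are no farther apart. Because $Z$ has a negative upper curvature bound, the angle at $\phi x$ is at most the apex angle of a hyperbolic isosceles triangle with legs $s$ and base $2s\sin(\theta/2)$. That angle is less than $\theta$, as claimed.

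Now suppose that two tight chords meet at a point outside $\rr$. Distinct chords cannot overlap, so they cross at some angle $\theta\in(0,\pi)$. Lift them so that they cross at $x\in Y$. The image of the first is a geodesic through $\phi x$, and its two halves make the angle $\pi$. Compare both halves with one half of the image of the second. The claim and the triangle inequality for angles give $\pi<\theta+(\pi-\theta)$, which is absurd.

Finally, suppose that the tight chords at a point of $\rr$ do not lie in a closed half-plane. Then the angles $\theta_1,\ldots,\theta_m$ between consecutive ones are all less than $\pi$, and their sum is $2\pi$. Lift them to consecutive chords $e_0,e_1,\ldots,e_m$ at a cone point $a$. Here $e_m$ is the image of $e_0$ under a generator of the stabilizer of $a$. By (d), $\phi e_m$ is the image of $\phi e_0$ under a generator of the stabilizer of $\phi a$. By (a), their angular coordinates differ by $2\pi$. But by the claim and (a), the angular coordinates of $\phi e_{i-1}$ and $\phi e_i$ differ by less than $\theta_i$. Hence $2\pi<\sum\theta_i=2\pi$, a contradiction.
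\end{proof}

\section{The Farkas Lemma and the Maxwell--Cremona Theorem}\label{maxwells}

It remains to prove Proposition \ref{velocity}. The argument is the maximum principle of \cite{cdr}. We include it because we cannot assume that the points are in general position.

\begin{proof}[Proof of Proposition \ref{velocity}]
Suppose that no such velocities exist. By the Farkas Lemma, there are numbers $\omega_{ij}=\omega_{ji}$ satisfying
\begin{equation}\label{equilibrium}
\sum_j\omega_{ij}(r_i-r_j)=0\quad\text{for every $i$,}
\end{equation}
such that $\omega_{ij}\geq0$ whenever $[r_i,r_j]\notin T$, and $\omega_{ij}>0$ on the omitted side.

Let $\nu_{ij}$ be a unit normal to $[r_i,r_j]$, and let $ds_{ij}$ be length measure on that segment. Given (\ref{equilibrium}), the Maxwell--Cremona Theorem provides a continuous, compactly supported function $c$ on the plane whose distributional Hessian is
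\begin{equation}\label{hessian}
D^2c=\sum_{i<j}\omega_{ij}\,|r_i-r_j|\,\nu_{ij}\otimes\nu_{ij}\,ds_{ij}.
\end{equation}
This is the classical theorem, applied after subdividing the segments at their intersections. It is also a special case of \cite[Theorem 5.1]{pardon}.

The function $c$ is affine on each region cut out by the segments, so it vanishes outside the triangle. No other segment overlaps the omitted side. The inward normal derivative of $c$ therefore jumps by a positive amount across that side, and $c$ takes positive values just inside it. Thus $M=\max c$ is positive, and the set $\{c=M\}$ is compact. Let $x$ be an extreme point of its convex hull.

Since $T$ is pointed, $x$ is the center of an open half-disc meeting no chord of $T$. On this half-disc the measure (\ref{hessian}) is positive semidefinite. Hence $c$ is convex there, and by continuity on the closure. If $x\pm w$ are the ends of the bounding diameter, then
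\begin{equation}
c(x+w)+c(x-w)\geq2c(x)=2M.
\end{equation}
So both $x+w$ and $x-w$ lie in $\{c=M\}$, contrary to the choice of $x$.
\end{proof}

\section{Open Problems}

The motions constructed here are only claimed to be continuous, and they arise as limits of motions of finite sets. We therefore do not address the conjectures of \cite{pardon} on smoothness and on avoiding approximation by polygons.

Our proof also says nothing about uniqueness. We expect that the motion is unique in the following topological sense.

\begin{conjecture}
If $\gamma_0$ and $\gamma_1$ satisfy (\ref{inout}), then the space of normalized expansive motions from $\gamma_0$ to $\gamma_1$ is contractible.
\end{conjecture}

Rectifiability enters Theorem \ref{curves} through Crofton's formula and through the choice of short arcs, whereas Theorem \ref{main} applies to every simple closed curve.

\begin{problem}
Is there a form of Theorem \ref{curves}, stated in terms of the inside and the outside, that holds for all simple closed curves?
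\end{problem}

Finally, every expansion of a planar configuration can be realized continuously in $\R^4$, and Theorem \ref{main} says which ones can be realized in $\R^2$. In $\R^3$ a string cannot catch on a point, so a different kind of obstruction is needed to explain the examples of \cite{bc,belk,ctz}.

\begin{problem}
Which expansions of a finite planar configuration can be realized by an expansive motion in $\R^3$?
\end{problem}

\end{document}
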